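# Hironaka's theorems for all quasi-excellent schemes of characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the classical resolution algorithm to every noetherian quasi-excellent $\mathbb Q$-scheme, functorially for all regular morphisms. This gives order reduction of marked ideals, strong principalization, and resolution by blowing up regular, normally flat centres. The scheme to be resolved need not be reduced, catenary, finite-dimensional or embeddable in a regular scheme, and it need not have any derivations.

## 1. Introduction

All schemes are noetherian $\mathbb Q$-schemes, and *qe* means quasi-excellent.

A *boundary* on $X$ is a finite ordered list $E$ of locally principal closed subschemes. We write $E(x)$ for the members containing $x$. A regular closed subscheme $C$ *has snc with* $E$ if, at each $x\in C$, the equations of the members of $E(x)$ not containing $C$ near $x$ restrict to part of a regular system of parameters of $C$.

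When such a $C$ is blown up, each $H\in E$ is replaced by its total transform minus the exceptional divisor over the components of $C$ contained in $H$. The exceptional divisor is then appended to the list. For a simple normal crossings divisor on a regular scheme these are the usual notions.

A construction of blow-up sequences is *functorial* if it commutes with pullback by regular morphisms, up to omitting empty blow-ups and empty boundary members.

**Theorem 1 (order reduction).** *Let $X$ be a regular qe scheme, $E$ an ordered simple normal crossings divisor, $I\subset\mathcal O_X$ an ideal and $d\ge1$. There is a functorial sequence of blow-ups $X=X_0\leftarrow\dots\leftarrow X_t$ with the following properties, where $I_0=I$ and $I_{i+1}=I_{\rm exc}^{-d}I_i\mathcal O_{X_{i+1}}$.*

1. *Each centre $C_i$ is regular, has snc with the boundary $E_i$, and lies in $\{\operatorname{ord}I_i\ge d\}$.*
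2. *$I_t$ has order $<d$ everywhere.*

For $d=1$ this is strong principalization: $I\mathcal O_{X_t}$ is a monomial in the exceptional divisors.

**Theorem 2 (strong resolution).** *Let $X$ be a qe scheme with a boundary $E$. There is a functorial sequence of blow-ups $X=X_0\leftarrow\dots\leftarrow X_t$ such that:*

1. *Each centre $C_i$ is regular, is nowhere dense and has snc with $E_i$, and $X_i$ is normally flat along $C_i$.*
2. *$(X_t)_{\rm red}$ is regular and has snc with $E_t$, and $X_t$ is normally flat along it.*
3. *No centre has a point over the open set $U$ of points outside $E$ where $X_{\rm red}$ is regular and $X$ is normally flat along $X_{\rm red}$.*
4. *If $X$ is reduced, then for each $i$ either $C_i\subset\operatorname{Sing}X_i$, or $X_i$ is regular and $C_i$ lies in the support of $E_i$.*

If $X$ is closed in a regular scheme $Z$ and $E$ is the restriction of a simple normal crossings divisor, we can blow up the same centres in $Z$. This gives embedded resolution, independent of the embedding. Quasi-excellence is the natural limit: a scheme is qe if all integral schemes of finite type over it can be resolved [EGA, 7.9.5].

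### Previous results

Hironaka [Hi] proved resolution by normally flat centres and principalization, without functoriality, for schemes of finite type over a local qe ring. Villamayor [V] and Bierstone–Milman [BM97, BM08] gave canonical algorithms for varieties. Excellent schemes of dimension at most two are treated in [CJS].

Bierstone, Milman and Temkin [BMT] proved functoriality for regular morphisms of varieties, and extended the algorithm to localizations and Henselizations. They asked whether it extends to formal varieties (Remark 7.1(2)). They also asked whether a resolution induced by a regular morphism to a variety is independent of that morphism (Remark 7.6(2)).

Temkin [T08, T12, T18] resolved all generically reduced qe schemes, functorially and with regular centres, by a different procedure based on induction on codimension. He records four limitations:

- the centres need not be normally flat [T12, Remark 1.3.1];
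- generically non-reduced schemes are not treated [T12, Remark 1.2.2];
- the centres need not have snc with the boundary [T18, §1.1.3];
- strong principalization is not obtained [T18, §1.1.4].

Extending the classical algorithm to all qe schemes is posed as an open question in [T12, Remark 1.3.2(ii)].

The classical proofs are known to adapt to regular schemes with enough derivations; see the discussions in [MT, T25a]. But an excellent regular scheme can have no nonzero derivation. The closest precedent for this paper is [T25b], where Temkin overcame this obstacle for the weighted algorithm of [ATW, McQ]. That algorithm uses stack-theoretic weighted blow-ups and does not produce the sequences above.

Theorems 1 and 2 remove all four limitations. To my knowledge they are new in this generality even without functoriality. The two questions of [BMT] are answered in §7. Nothing is claimed in positive characteristic.

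### Method

We run the Bierstone–Milman recursion in each completed local ring, with two changes of convention. The Hilbert–Samuel function is normalized as in [CJS], and the monomial case uses the rule of [EV].

The difficulty is semicontinuity. Derivations and maximal contact exist only in the completions, and nothing relates the choices at different points. We first characterize each entry of the invariant by the existence of a monomial valuation with prescribed weights (Proposition 4.3). A jump of the invariant then forces the solvability of a finite system of polynomial equations, whose coefficients come from weighted initial forms. These forms spread out along subschemes, so Chevalley's theorem applies (Theorem 6.1).

Describing invariants by extremal weights goes back to Hironaka's characteristic polyhedra; see also [Sch, ATW, McQ]. The normal forms in §3 are a variant of the standard bases of [Hi, BM97].

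## 2. Families and monomial valuations

In §§2–4, $A$ is a complete regular local $\mathbb Q$-algebra. *Coordinates* are a regular system of parameters. Every subfield of $A$ extends to a coefficient field, and $\operatorname{ord}_{\mathfrak q}g\le\operatorname{ord}g$ for every prime $\mathfrak q$.

Coordinates $t_l$ with positive real weights define a *monomial valuation* $w$. The ideal $\{w\ge\rho\}$ is generated by the monomials of weight $\ge\rho$. We use two facts.

**(V1)** If $t'$ are coordinates with $w(t'_l)\ge w(t_l)$ for all $l$, then $w$ is monomial in $t'$ with the same weights. Indeed, the corresponding ideals are nested and have the same finite colength.

**(V2)** Let $\lambda\ge 0$. A derivation that lowers the weight of each coordinate by at most $\lambda$ lowers $w$ by at most $\lambda$. This is the Leibniz rule.

A *family* $G$ is a finite list of pairs $(g;b)$, with $g\in A$ and $b$ a positive integer called the *mark*. Put $w(G)=\min w(g)/b$, and define $\operatorname{ord}G$ and $\operatorname{ord}_{\mathfrak q}G$ likewise. All our families have order $\ge1$. We freely replace $(g;b)$ by $(ug^\ell;\ell b)$, with $u$ a unit. This changes none of these numbers.

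An *elimination* for $G$ is a decomposition $A=A'[[z]]$ such that
$$\partial_z^{\,b-1}g=\text{unit}\cdot z\quad\text{for some }(g;b)\in G .$$
Its *coefficient family* $R$ on $A'$ consists of the pairs $(g_l;b-l)$, $l<b$, where $(g;b)\in G$ and $g=\sum g_lz^l$. The definitions give the following.

**(E1)** If $w$ is monomial in $z$ and coordinates of $A'$, and $w(z)=\lambda$, then $w(G)\ge\lambda$ if and only if $w(R)\ge\lambda$.

**(E2)** We have $\operatorname{ord}_{\mathfrak q}G\ge1$ if and only if $z\in\mathfrak q$ and $\operatorname{ord}_{\mathfrak q}R\ge1$. In that case $\widehat{A_{\mathfrak q}}=\widehat{A'_{\mathfrak q}}[[z]]$ is again an elimination. Here we also write $\mathfrak q$ for $\mathfrak q\cap A'$.

**Lemma 2.1.** *Let $A=A'[[z]]$ be an elimination for $G$. Let $w$ be monomial in coordinates some of which are called boundary variables, each of these being equal to $z$ or lying in $A'$. Suppose that $w(G)\ge\lambda>0$ and that every coordinate of weight $>\lambda$ lies in $A'$.*

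*Then $w(z)=\lambda$. Moreover $w$ is monomial, with the same list of weights, in $z$ and coordinates of $A'$ that include its boundary variables. In particular $w(R)\ge\lambda$.*

*Proof.* By (V2), $\partial_z$ lowers $w$ by at most $\lambda$. Hence $w(z)\ge\lambda$.

If $z$ is not a boundary variable, its linear part involves some coordinate $t_1\notin A'$. Then $w(z)\le w(t_1)\le\lambda$, and (V1) lets us replace $t_1$ by $z$. So in all cases $z$ is a coordinate of weight $\lambda$.

The retraction $A\to A'$ is $g\mapsto\sum(-z)^l\partial_z^lg/l!$, so it does not lower $w$. Apply it to the other coordinates and use (V1) and (E1). ∎

## 3. The Hilbert–Samuel function

Let $O=A/I$ have embedding dimension $e$, and put $n=\dim A$. Let $\gamma$ be the largest height of a minimal prime of $I$. Define
$$P_O=\sum_l\dim(\mathfrak m_O^l/\mathfrak m_O^{l+1})\,\zeta^l,\qquad \kappa=(1-\zeta)^nP_O,\qquad h(O)=\kappa/(1-\zeta)^{\gamma}.$$
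Since $n-\gamma$ is the least dimension of a component, $h$ depends only on $O$. We order power series lexicographically. Then $h\ge1$, with equality exactly when $O$ is regular.

A *standard family* is a family $(g_i;b_i)$ in $I$ such that the degree-$b_i$ parts of the $g_i$ generate the ideal $\operatorname{in}I$ of the tangent cone. A regular centre is *permissible* if $O$ is normally flat along it.

We use the following results of Hironaka, Bennett and Singh; see [CJS, Chapters 2 and 3]. The inequalities in them are coefficientwise.

**(H1)** If $\dim O/\mathfrak q=m$, then $P_{O_{\mathfrak q}}/(1-\zeta)^{m+1}\le P_O/(1-\zeta)$. When $O/\mathfrak q$ is regular, equality is equivalent to permissibility, and also to the existence of a standard family with $\operatorname{ord}_{\mathfrak q}\ge1$. In that case $\operatorname{gr}_{\mathfrak m}O$ is a polynomial ring in $m$ variables over the closed fibre of $\operatorname{gr}_{\mathfrak q}O$.

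**(H2)** Let $x'$ lie over the closed point in the blow-up of a permissible centre $C$, with residual transcendence degree $\delta$. Then $P_{O_{x'}}/(1-\zeta)^{\delta+1}\le P_O/(1-\zeta)$. If equality holds, then $x'\in\mathbb P(\mathrm{Dir}/T C)$. Here $\mathrm{Dir}$ is the space of translations preserving the tangent cone.

**(H3)** There is no infinite strictly decreasing sequence of series $P_O/(1-\zeta)$.

**Lemma 3.1.** *Let $O'$ be $\widehat{O_{\mathfrak q}}$, or $\widehat{O_{x'}}$ as in (H2), with its natural ambient ring. Then $h(O')\le h(O)$, and equality implies $\kappa'=\kappa$. For $O'=\widehat{O_{\mathfrak q}}$, the equality $\kappa'=\kappa$ implies that $\mathfrak q$ contains all minimal primes and that $h(O')=h(O)$.*

*Proof.* We have $\kappa'\le\kappa$ by (H1) and (H2), and $\gamma'\le\gamma$. This gives the first assertion. For the second, apply (H1) to the image $\bar O$ of $O$ in $O_{\mathfrak q}$. It forces $P_{\bar O}=P_O$, so $O$ injects into $O_{\mathfrak q}$. Hence $\mathfrak q$ contains all minimal primes and $\gamma'=\gamma$. ∎

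Let $\Delta\subset\mathbb N^r$ be the set of exponents outside a monomial ideal with minimal generators $y^{\alpha_i}$. Put $d_i=|\alpha_i|$. A superscript $\Delta$ denotes series involving only the $y^\beta$ with $\beta\in\Delta$. Note that $\Delta$ contains every exponent obtained by lowering an $\alpha_i$ or an element of $\Delta$.

A *normal form* for $I$ consists of a decomposition $A=B[[y_1,\dots,y_r]]$, such a set $\Delta$, and elements $f_i\in I$ satisfying the following conditions. Here $K$ is the residue field.

- **(N1)** $f_i-y^{\alpha_i}\in A^\Delta$.
- **(N2)** Modulo $\mathfrak m_B$, each $f_i$ has order $d_i$, and the initial forms $F_i\in K[y]$ satisfy $(F_i)+K[y]^\Delta=K[y]$.
- **(N3)** $\kappa=(1-\zeta)^r\sum_{\beta\in\Delta}\zeta^{|\beta|}$.
- **(N4)** The $y_l$ lie in the ideal generated by the $\partial_y^\beta f_i$ with $|\beta|=d_i-1$.

**Lemma 3.2.** *Conditions (N1)–(N3) imply that $I\cap A^\Delta=0$ and that $(f_i;d_i)$ is a standard family. Normal forms exist.*

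*Proof.* By (N2) and completeness,
$$B[[y]]=(f_i)+B[[y]]^\Delta. \tag{3.1}$$
This holds over any complete local base $B$, regular or not.

Write $B=K[[u]]$. By (3.1), the monomials $u^\sigma y^\beta$ of degree $\le l$ with $\beta\in\Delta$ span $O/\mathfrak m^{l+1}$. By (N3) they are a basis. Hence $I\cap A^\Delta=0$, $\operatorname{ord}f_i=d_i$, and $\operatorname{in}I\cap(\operatorname{gr}A)^\Delta=0$. By (N2) and graded Nakayama, $\operatorname{gr}A=(\operatorname{in}f_i)+(\operatorname{gr}A)^\Delta$. So the $\operatorname{in}f_i$ generate $\operatorname{in}I$.

For existence, choose $A=K[[u,y]]$ so that $\operatorname{in}I$ is generated by forms in $y$, with $r$ minimal. Let $F_i$ be a reduced Gröbner basis of these forms, with leading exponents $\alpha_i$. Then $A=I\oplus A^\Delta$, compatibly with orders. The component $f_i$ of $y^{\alpha_i}$ in $I$ has initial form $F_i$, and (N1)–(N3) hold.

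By minimality of $r$, the derivatives of order $d_i-1$ of the $F_i$ span all linear forms in $y$. So $r$ of the corresponding derivatives of the $f_i$ generate an ideal $(y-\varphi(u))$. Replacing $y$ by $y-\varphi(u)$ preserves (N1)–(N3) and gives (N4). ∎

**Lemma 3.3.** *Fix a normal form, and let $O'$ be as in Lemma 3.1, with $h(O')=h(O)$.*

*(a) If $O'=\widehat{O_{\mathfrak q}}$, then $\operatorname{ord}_{\mathfrak q}f_i=d_i$, all $y_l\in\mathfrak q$, and the $f_i$ give a normal form in $\widehat{B_{\mathfrak q}}[[y]]$.*

*(b) If $O'=\widehat{O_{x'}}$, the exceptional ideal has a generator $\xi\in B$. The ambient ring is $B'[[y/\xi]]$, where $B'$ is a completed local ring of the blow-up of $\operatorname{Spec}B$. The $f_i/\xi^{d_i}$ give a normal form in it.*

*Proof.* (a) Write $A=K[[u,y]]$ and consider the Taylor map
$$\theta:A\to(A/\mathfrak q)[[U,Y]]\subset k(\mathfrak q)[[U,Y]],\qquad g\mapsto g(u+U,y+Y).$$
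It is injective on the cotangent space of $A_{\mathfrak q}$. To see this, choose coordinates so that $A/\mathfrak q$ is a finite extension of the power series ring in the first $m$ of them. The minimal polynomials of the other $n-m$ coordinates lie in $\mathfrak q$. They are separable, so their differentials are independent modulo $\mathfrak q$.

Thus $k(\mathfrak q)[[U,Y]]$ is a power series ring over $\widehat{A_{\mathfrak q}}$. Its quotient by $\theta I$ therefore has the series $\kappa'=\kappa$.

The $\theta f_i$ satisfy (N1) and (N2) over $(A/\mathfrak q)[[U]]$. By (3.1), the monomials $U^\sigma Y^\beta$ with $\beta\in\Delta$ and degree $\le l$ span that quotient modulo degree $>l$. Since $\kappa'=\kappa$, they are independent. Hence $\operatorname{ord}_{\mathfrak q}f_i=\operatorname{ord}\theta f_i=d_i$, and (N4) gives $y_l\in\mathfrak q$.

Conditions (N1), (N3) and (N4) now hold at $\mathfrak q$. So does (N2), by Nakayama's lemma over $B$ in each degree.

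(b) By (H1) and Lemma 3.1, part (a) applies to the centre. For $v\in\mathrm{Dir}$, the form $\partial_v\operatorname{in}f_i$ lies in $\operatorname{in}I\cap(\operatorname{gr}A)^\Delta=0$. So $\operatorname{in}f_i$ is invariant under $\mathrm{Dir}$. By (N4), the linear forms $y_l$ vanish on $\mathrm{Dir}$.

By (H2), the point $x'$ therefore lies on the strict transform of $\{y=0\}$. This gives $\xi$ and $B'$. Invariance under translation by a vector representing $x'$ shows that $f_i/\xi^{d_i}\equiv F_i(y/\xi)$ modulo $\mathfrak m_{B'}$. This proves (N2). Conditions (N1) and (N4) follow by substitution, and (N3) follows from $\kappa'=\kappa$. ∎

The next lemma says that a normal form has weights at least as large as those of any standard family.

**Lemma 3.4.** *Fix a normal form. Let $w$ be a monomial valuation such that each $\partial/\partial y_l$ lowers $w$ by at most $\lambda>0$. Let $(g_i;b_i)$ be a standard family with $w(g_i)\ge b_i\lambda$. Then*
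$$f_j=\sum_iq_{ji}g_i\quad\text{with}\quad w(q_{ji})\ge(d_j-b_i)\lambda .$$

*Proof.* Let $\theta:A\to A[[Y]]$ be the $B$-linear substitution $y\mapsto y+Y$. Give each $Y_l$ weight $\lambda$. Then $\theta$ does not lower $w$.

Fix a coefficient field $K$ of $A$. Let $\bar G_i\in K[Y]$ be the degree-$b_i$ part of $\theta g_i$ modulo $\mathfrak m_A$. These forms generate the ideal $(F_j)$. So each monomial can be written homogeneously as $Y^\alpha=\sum p_i\bar G_i+\rho$, with $\rho\in K[Y]^\Delta$. For a term $a$ in the coordinates of $w$,
$$aY^\alpha=\sum ap_i\,\theta g_i+a\rho-\sum ap_i(\theta g_i-\bar G_i).$$
Each term of the last sum has weight at least $w(aY^\alpha)$. It has either larger total degree than $aY^\alpha$, or the same total degree and smaller $Y$-degree. Iteration therefore converges, and gives
$$Y^{\alpha_j}\equiv\sum Q_{ji}\,\theta g_i \pmod{A[[Y]]^\Delta},\qquad w(Q_{ji})\ge(d_j-b_i)\lambda .$$
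The $\theta f_j$ satisfy (N1)–(N3) for the ideal generated by $\theta I$, over the base $A$. By Lemma 3.2 this ideal meets $A[[Y]]^\Delta$ in zero. Hence $\theta f_j=\sum Q_{ji}\theta g_i$. Now set $Y=0$. ∎

## 4. Frames and tests

We treat the *ideal case* (Theorem 1) and the *scheme case* (Theorem 2) together. Let $O$ be a complete local ring with a boundary $E$, all of whose members contain the closed point. In the ideal case, $O$ is regular, $E$ has simple normal crossings, and we are given an ideal $I$ of order $\ge d$.

An *embedding* is a surjection $A\to O$ together with *boundary variables* $x_H\in A$, for $H\in E$. These must be part of a coordinate system and map to equations of the $H$. They are specified only up to units. The *excess* of the embedding is $n-e$. In the ideal case we use only $A=O$. In the scheme case, $I$ denotes the kernel.

**Lemma 4.1.** *Two embeddings of the same excess are isomorphic.*

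*Proof.* Lift a coefficient field $K$ of $O$ to both rings, and adjust the $x_H$ by units so that their images agree. Both rings are then power series rings over $\Lambda=K[[x_H:H\in E]]$ in the same number of variables. Choose a $\Lambda$-homomorphism between them over $O$.

Their cotangent spaces relative to $\Lambda$ have the same dimension and surject onto that of $O$. So we can change the images of the variables by elements of the kernel to get an isomorphism on these cotangent spaces. The homomorphism is then an isomorphism. ∎

Suppose we are given subsets $E=E^{>-1}\supset E^{>0}\supset E^{>1}\supset\cdots$, called *labels*. Put $E^j=E^{>j-1}\setminus E^{>j}$. At level $j$, the members of $E^{>j}$ are *new* and the others are *old*. In the ideal case we require $E^0=\emptyset$.

**Companions.** Let $R_j$ be a family on a ring having the $x_H$, $H\in E^{>j-1}$, among its coordinates. If $R_j=0$, put $\nu_j=\infty$. Otherwise put
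$$\mu_H=\operatorname{ord}_{(x_H)}R_j,\qquad M_j=\prod_{H\in E^{>j-1}}x_H^{\mu_H},\qquad\nu_j=\operatorname{ord}R_j-\sum\mu_H .$$
Suppose $0<\nu_j<\infty$, and let $\ell$ clear denominators. For $(g;b)\in R_j$, write $g^\ell=M_j^{\ell b}g^\flat$. The pairs $(g^\flat;\ell b\nu_j)$ form a family $R_j^\flat$ of order $1$. The *companion* is
$$G_j=R_j^\flat\ \cup\ \{(M_j^\ell;\ell(1-\nu_j))\}\ \cup\ \{(x_H;1):H\in E^j\},$$
where the middle pair is omitted if $\nu_j\ge1$. Note that $\operatorname{ord}_{\mathfrak q}G_j\ge1$ implies $\operatorname{ord}_{\mathfrak q}R_j\ge1$.

**Frames.** Put $c=n-e$ if $O$ is regular, and $c=n-e+1$ otherwise. A *frame of length $k\ge0$* consists of the following.

1. An embedding and a *base family* $F$. In the ideal case, $F$ is a list of generators of $I$, each with mark $d$; we call every such family standard. In the scheme case, $F=(f_i;d_i)$ is a normal form with $x_H\in B$ for all $H\in E^{>0}$.
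2. Level $0$: a sequence of $c$ eliminations, starting from $G_0=F\cup\{(x_H;1):H\in E^0\}$ and passing each time to the coefficient family. The result is a family $R_1$ on a ring $A_1$.
3. Levels $j=1,\dots,k$: we require $0<\nu_j<\infty$, and choose an elimination $A_j=A_{j+1}[[z_j]]$ for $G_j$, with coefficient family $R_{j+1}$.

In each elimination, every boundary variable of the current ring must either lie in the smaller ring, or be old and be the eliminated variable. We write $N\subset\operatorname{Spec}A$ for the zero set of all the eliminated variables.

For a family $G$ at a given level, take the degree-$b$ parts of its members $(g;b)$, modulo the new boundary variables. Let $\tau(G)$ be the least number of linear forms in which all these forms can be written. An elimination lowers $\tau$ by at most one.

**Lemma 4.2.** *Every base family extends to a frame of length $0$. A frame of length $k$ with $0<\nu_{k+1}<\infty$ extends to length $k+1$ if $\tau(R^\flat_{k+1})\ge1$ at level $k+1$.*

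*Proof.* We show that an elimination exists whenever $\tau\ge1$.

If an old variable $x_H$ remains in the current ring, then the current family contains a power of $(x_H;1)$, up to a unit. Indeed, such a pair survives every elimination of another variable. It also survives the formation of companions, since it forces $M=1$ and $\nu=1$. In this case we eliminate $x_H$.

Otherwise all remaining boundary variables are new. After a linear change of the other coordinates, some $(g;b)$ contains the monomial $t_1^b$, with $t_1$ not a boundary variable. Then $\partial_{t_1}^{b-1}g$ is a unit times $z=t_1-\varphi(t_2,\dots)$, which gives an elimination.

At level $0$ in the scheme case, (N4) gives $\tau(G_0)\ge r$. By (N3), $r=n-e+\#\{\beta\in\Delta:|\beta|=1\}$. The last summand vanishes only when $O$ is regular. So $r\ge c$, and $c$ eliminations are possible. ∎

**Tests.** Fix a frame of length $k$. A *test* consists of a valuation $w$ on $A$, monomial in coordinates that include all boundary variables, and numbers $\lambda_0\ge\dots\ge\lambda_k>0$, such that:

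- **(T1)** $\lambda_{j-1}=w(M_j)+\nu_j\lambda_j$ for $1\le j\le k$, and $w(x_H)=\lambda_j$ for $H\in E^j$, $0\le j\le k$.
- **(T2)** The coordinates other than the $x_H$, $H\in E^{>k}$, have weights $\lambda_0$ ($c$ times), $\lambda_1,\dots,\lambda_k$, and a remaining list of weights $\le\lambda_k$, called the *tail*.
- **(T3)** Some standard family has weight $\ge\lambda_0$.

This definition involves only the embedding, the labels, and the $M_j,\nu_j$ for $j\le k$. It does not involve the base family or the eliminations.

**Proposition 4.3.** *(a) Let $w$ be a valuation on $A_{k+1}$, monomial in coordinates including its boundary variables. Suppose that $0<\lambda\le w(R_{k+1})$ and that all coordinates other than the $x_H$, $H\in E^{>k}$, have weight $\le\lambda$. Put $\lambda_k=\lambda$ and define, for decreasing $j$,*
$$w(z_j)=\lambda_j,\qquad\lambda_{j-1}=w(M_j)+\nu_j\lambda_j .$$
*Give the variables eliminated at level $0$ weight $\lambda_0$. The result is a test, and $w(F)\ge\lambda_0$.*

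*(b) Every test arises in this way.*

*Proof.* (a) Use descending induction on $j$. If $w(R_{j+1})\ge\lambda_j$, then $w(G_j)\ge\lambda_j$ by (E1). The three parts of $G_j$ give, respectively,
$$w(R_j)\ge\lambda_{j-1},\qquad\lambda_{j-1}\ge\lambda_j,\qquad w(x_H)\ge\lambda_j\quad(H\in E^j).$$
The middle inequality is automatic when $\nu_j\ge1$. The last is an equality, because all coordinates of $A_j$ outside $E^{>k}$ have weight $\le\lambda_j$. At level $0$, (E1) gives $w(G_0)\ge\lambda_0$, which completes the verification in the same way.

(b) Let $w$ be a test. We first show that $w(F)\ge\lambda_0$. This is clear in the ideal case. In the scheme case, every coordinate of weight $>\lambda_0$ is a unit multiple of an element of $B$. So (V2) and Lemma 3.4 apply.

Thus $w(G_0)\ge\lambda_0$. Applying Lemma 2.1 $c$ times removes $c$ weights $\lambda_0$ from the list and gives $w(R_1)\ge\lambda_0$.

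Suppose we have reached $A_j$ with $w(R_j)\ge\lambda_{j-1}$. Condition (T1) and the inequality $\lambda_{j-1}\ge\lambda_j$ give $w(G_j)\ge\lambda_j$. By (T2), the remaining coordinates outside $E^{>k}$ have weight $\le\lambda_j$. Lemma 2.1 removes one weight $\lambda_j$ and gives $w(R_{j+1})\ge\lambda_j$. ∎

**Corollary 4.4.** *The numbers $\nu_j$ and the exponents of $M_j$, for $j\le k+1$, are the same for all frames of length $k$ with the given labels.*

*Proof.* In the scheme case we may adjoin to $A$ a variable mapping to zero, add it to the normal form, and eliminate it first. So by Lemma 4.1 we may assume that two given frames have the same embedding. By induction on $k$, they have the same tests.

For $a=(a_H)_{H\in E^{>k}}$ with all $a_H\ge1$, let $w_a$ be the valuation on $A_{k+1}$ giving $x_H$ weight $a_H$ and the other coordinates weight $1$. By (V1) it does not depend on the choice of those coordinates. Proposition 4.3 gives
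$$w_a(R_{k+1})=\sup\{\lambda_k:\ \text{tests with }w(x_H)=a_H\text{ and tail }(1,\dots,1)\}. \tag{4.1}$$
Taking all $a_H=1$ recovers $\operatorname{ord}R_{k+1}$. Letting one $a_H$ tend to infinity recovers $\mu_H$. ∎

**Lemma 4.5.** *Let $O\to O'$ be a flat local homomorphism of complete local rings with regular closed fibre. Pull back the boundary, the labels and, in the ideal case, the ideal. Then $h(O')=h(O)$, and a frame for $O$ induces a frame for $O'$ with the same $M_j$ and $\nu_j$.*

*Proof.* Write $A=K[[t]]$. Extend the image of $K$ to a coefficient field $K'$ of $O'$, and let $s$ lift coordinates of the closed fibre. Put $A'=K'[[t,s]]$. The surjection $A'\otimes_AO\to O'$ is an isomorphism on closed fibres, hence an isomorphism by flatness. So $A'$ is an embedding with the same $\kappa$, $\gamma$ and $c$.

A decomposition $A=S[[z]]$ extends to $A'=S'[[z]]$: extend a coefficient field of $S$ to one of $A'$, and adjoin $s$ and the coordinates of $S$. Do this for $S=B$ and for $S=A_{k+1}$, and keep the same families. ∎

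## 5. The invariant

Consider a tower $X_0\leftarrow\dots\leftarrow X_i$ of blow-ups of qe schemes, with regular centres $C_l$ having snc with the boundaries. For $x\in X_i$, write $x_l$ for its image in $X_l$, and put $O=\widehat{\mathcal O}_{X_i,x}$.

In the scheme case put $h(x)=h(O)$. In the ideal case put $h(x)=1$ if $\operatorname{ord}_xI_i\ge d$; otherwise put $h(x)=0$ and $\operatorname{inv}(x)=(0)$.

We define $\operatorname{inv}$ by induction on $i$, for *admissible* towers. This means that $\operatorname{inv}$ is locally constant and $h\neq0$ on each earlier centre. The invariant is a sequence
$$\operatorname{inv}(x)=(h,s_0;\ \nu_1,s_1;\ \dots;\ \nu_k,s_k;\ \nu_{k+1}),\qquad\nu_{k+1}\in\{0,\infty\},$$
ordered lexicographically. Let $\iota_0=h$, let $\iota_j$ be the truncation after $\nu_j$, and let $\operatorname{inv}_j=(\iota_j,s_j)$.

Given $\iota_j(x)$, let $E^{>j}(x)$ consist of those $H\in E^{>j-1}(x)$ that come from the exceptional divisor of a blow-up $X_{l+1}\to X_l$ with $\iota_j(x_l)=\iota_j(x)$. The one exception is that $E^{>0}(x)=E_i(x)$ in the ideal case. Put $s_j=\#E^j(x)$. Then read $\nu_{j+1}$ from any frame of length $j$, using Corollary 4.4. Stop when it is $0$ or $\infty$. Each level lowers the dimension, so this happens after at most $e$ levels.

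We prove the next two propositions together, by induction on $i$. The proof of the first uses the second only on $X_{i-1}$.

**Proposition 5.1.** *(a) The frames required by the definition exist, with excess at most $\#E_i$. If $0<\nu_{k+1}(x)<\infty$, a frame of length $k$ can be chosen with $\tau(R^\flat_{k+1})\ge1$ at level $k+1$.*

*(b) Let $\bar x=x_{i-1}$. Then $\operatorname{inv}(x)\le\operatorname{inv}(\bar x)$, with equality if $\bar x\notin C_{i-1}$.*

*(c) Suppose $\bar x\in C_{i-1}$ and $\operatorname{inv}_k(x)=\operatorname{inv}_k(\bar x)$. For every frame of length $k$ at $\bar x$, the point $x$ lies on the strict transform of $N$. The transforms $z/\xi$ of the eliminated variables and $(g/\xi^b;b)$ of the pairs form a frame at $x$, for a suitable equation $\xi$ of the exceptional divisor.*

*Proof.* Nothing changes away from the centre. So assume that $i=0$ or $\bar x\in C_{i-1}$. The definition of the labels gives the following, apart from the exception at level $0$ in the ideal case.

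- If $i=0$ or $\iota_j(x)<\iota_j(\bar x)$, then $E^{>j}(x)=\emptyset$.
- If $\iota_j(x)=\iota_j(\bar x)$, then the exceptional divisor is new at level $j$, and the other members through $x$ keep their status. Thus $s_j(x)\le s_j(\bar x)$.

When $i>0$, let $\mathfrak q$ be the prime of the centre at $\bar x$. Since $\operatorname{inv}$ is locally constant on the centre, Proposition 5.2 shows that all families of a frame at $\bar x$ have $\operatorname{ord}_{\mathfrak q}\ge1$. So does its last residual family $R^\flat$, when defined. In the scheme case the centre is permissible, by Lemma 3.1 and (H1).

*Transforming an elimination.* Suppose the transform of $G$ has order $\ge1$ at $x$. The operator $\xi\partial_z$ is a derivation of the local ring of the blow-up, and
$$\xi\partial_z(g/\xi^b)=(\partial_zg)/\xi^{b-1}-b(\partial_z\xi)\,g/\xi^b .$$
So $(\partial_zg)/\xi^{b-1}$ has order $\ge b-1$ at $x$. Iterating, we find that $z/\xi$ vanishes at $x$. We may therefore choose $\xi$ in the smaller ring. The formula
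$$g/\xi^b=\sum_l(g_l/\xi^{b-l})(z/\xi)^l$$
shows that $z/\xi$ gives an elimination, and that its coefficient family is the transform of the old one.

*Transforming a companion.* For $0<\nu<\infty$ we have
$$(g/\xi^b)^\ell=(M\xi^{\nu-1})^{\ell b}\cdot g^\flat/\xi^{\ell b\nu}.$$
Since $\operatorname{ord}_{\mathfrak q}R^\flat=1$, the transform of $R^\flat$ is not divisible by $\xi$. Orders along the other boundary divisors do not change. So the monomial factor at $x$ is $M\xi^{\nu-1}$, up to a unit.

Choose $(g;b)\in R^\flat$ of order $b$. On the projective space over $\bar x$, the function $g/\xi^b$ is the dehomogenization of a nonzero form of degree $b$. It thus has order $\le b$ at $x$. Hence $\nu(x)\le\nu(\bar x)$. If $\nu$ and $s$ are both unchanged, the companion at $x$ is the transform of the companion at $\bar x$.

If $\tau(R^\flat)\ge1$, we can choose this form to be nonzero modulo the new boundary variables. The new divisors through $x$ cut out a linear subspace of the fibre on which the form is nonzero. So $\tau(R^\flat)\ge1$ persists whenever $\nu$ is unchanged.

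The values $\nu=0$ and $\nu=\infty$ are clearly preserved by the transform.

*Conclusion.* We have $h(x)\le h(\bar x)$. In the scheme case, if $i=0$ or $h$ drops, adjoin the boundary variables to a minimal embedding and choose any normal form. If $h$ is unchanged, use Lemma 3.3(b). This preserves the excess and $c$, and the new boundary variables lie in $B'$. In all cases, Lemma 4.2 gives a frame of length $0$.

Now proceed level by level. As long as the truncated invariant is unchanged, the two computations above prove (b), (c) and the assertion about $\tau$. Once it drops, or if $i=0$, there are no new divisors at the later levels, so $\tau(R^\flat)\ge1$ is automatic. Lemma 4.2 supplies the next frame in either case. ∎

**Proposition 5.2.** *Let $\mathfrak q$ be a prime of $O$, with image $p\in X_i$. Then $\operatorname{inv}(p)\le\operatorname{inv}(x)$.*

*Fix a frame of length $k$ at $x$, and suppose $h(p)=h(x)$. Then*
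$$\operatorname{inv}_k(p)=\operatorname{inv}_k(x)\iff\mathfrak q\in N\text{ and }\operatorname{ord}_{\mathfrak q}R_{k+1}\ge1 .$$
*In that case $E^j(p)=E^j(x)$ for $j\le k$. Moreover the frame localizes to a frame for $\widehat{O_{\mathfrak q}}$, which computes $M_j(p)$ and $\nu_j(p)$ for $j\le k+1$. In particular $M_j(p)$ is obtained from $M_j(x)$ by omitting the divisors not through $p$.*

*Proof.* The formal fibres are regular, so Lemma 4.5 applies to $\widehat{\mathcal O}_{X_i,p}\to\widehat{O_{\mathfrak q}}$. We may therefore compute at $\mathfrak q$. In particular $h(p)\le h(x)$.

Suppose $\iota_j(p)=\iota_j(x)$. If $H\ni p$ comes from the blow-up of $C_l$, then $p_l$ and $x_l$ lie on the same component of $C_l$. Thus $\iota_j(p_l)=\iota_j(x_l)$, so $H$ is new at $p$ exactly when it is new at $x$. Therefore
$$E^j(p)=E^j(x)\cap E_i(p). \tag{5.1}$$

Suppose $h(p)=h(x)\ne0$. The base family localizes, by Lemma 3.3(a) in the scheme case, and $c$ is unchanged. By (5.1), $s_0(p)\le s_0(x)$, with equality exactly when $\operatorname{ord}_{\mathfrak q}G_0\ge1$. Now (E2) proves the case $k=0$.

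Suppose that a frame of length $k$ localizes. If $R_{k+1}=0$, both invariants end with $\infty$. Otherwise, orders along the divisors through $\mathfrak q$ are unchanged by localization, so
$$\nu_{k+1}(p)=\operatorname{ord}_{\mathfrak q}R_{k+1}-\operatorname{ord}_{\mathfrak q}M_{k+1}\le\nu_{k+1}(x).$$
If equality holds and the value is positive, (5.1) gives $s_{k+1}(p)\le s_{k+1}(x)$. Both entries are unchanged exactly when $\operatorname{ord}_{\mathfrak q}G_{k+1}\ge1$. This last condition also implies $\operatorname{ord}_{\mathfrak q}R_{k+1}\ge1$. So (E2) completes the induction. ∎

If $\operatorname{inv}(x)$ ends with $\nu_{k+1}=0$, write $M_{k+1}=\prod x_H^{\mu_H}$. Put
$$\Gamma(x)=\max\Big\{\big(-\#J,\ \textstyle\sum_{H\in J}\mu_H,\ J\big)\ :\ J\subset E^{>k}(x),\ \sum_{H\in J}\mu_H\ge1\Big\}.$$
Here $J$ is read as an increasing tuple of indices, and the order is lexicographic. Let $\operatorname{inv}^+=(\operatorname{inv},\Gamma)$ in this case, and $\operatorname{inv}^+=\operatorname{inv}$ otherwise.

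**Corollary 5.3.** *The function $\operatorname{inv}^+$ does not increase under generization. Suppose $h(x)\neq0$, and take a frame of maximal length $k$. The subset of $\operatorname{Spec}O$ where $\operatorname{inv}^+=\operatorname{inv}^+(x)$ is $N$ if $\nu_{k+1}=\infty$. If $\nu_{k+1}=0$, it is $N\cap\bigcap_{H\in J}H$, where $J$ realizes $\Gamma(x)$.*

*Proof.* Let $\mathfrak q$ be the generic point of the indicated coordinate subspace. Then $\operatorname{ord}_{\mathfrak q}R_{k+1}\ge1$. Going back through the frame gives $\operatorname{ord}_{\mathfrak q}F\ge1$. So the subspace lies in $\operatorname{Spec}O$, and $h$ is constant on it, by (H1) and Lemma 3.1 in the scheme case. The rest follows from Proposition 5.2. ∎

## 6. Semicontinuity

**Theorem 6.1.** *On every stage of an admissible tower, $\operatorname{inv}^+$ takes finitely many values and is upper semicontinuous.*

*Proof.* Write $X$ for the stage and $E$ for its boundary. Let $V\subset X$ be an integral closed subscheme with generic point $\eta$. It suffices to show that $\operatorname{inv}^+$ is constant on a dense open subset of $V$. Indeed, noetherian induction then gives finitely many values and constructible level sets. By Corollary 5.3 the sets $\{\operatorname{inv}^+\ge\alpha\}$ are stable under specialization, hence closed.

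We shrink $X$ freely to affine neighbourhoods of $\eta$. By quasi-excellence and generic flatness, we may assume that $V$ is regular and that $X$ is normally flat along $V$. We may also assume that $E(x)=E(\eta)$ on $V$.

In the scheme case, $h$ is then constant on $V$. In the ideal case, if $I_\eta\neq0$, shrink so that an element of $I$ of least order along $V$ has nowhere vanishing initial form along $V$. Then $h$ is constant there too. We may assume $h\ne0$.

By (5.1), constancy of $\iota_k$ implies constancy of $\operatorname{inv}_k$. So suppose that $\operatorname{inv}_k$ is constant on $V$. Write $\mu(x)$ for the order of $R_{k+1}$ at $x$, and put $\lambda=\mu(\eta)$. If $\lambda=\infty$, we are done by Proposition 5.2.

Otherwise that proposition shows that $E^0,\dots,E^k$ and $M_1,\dots,M_{k+1}$ are constant on $V$, and that $\mu\ge\lambda$. We will prove:
$$\text{the set }\{x\in V:\mu(x)>\lambda\}\text{ is not dense in }V. \tag{6.1}$$
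Then $\iota_{k+1}$ is generically constant, and so is $\Gamma$ if it is defined. Induction on $k$ finishes the proof.

**Step 1: spreading out initial forms.** Take a frame of length $k$ at $\eta$. In the scheme case, enlarge its embedding to have excess at least $\#E$. Apply Proposition 4.3(a) with $\lambda_k=\lambda$ and with weight $1$ on all coordinates of $A_{k+1}$. We get a test $w$, monomial in coordinates $t_1,\dots,t_n$, whose weights are rational and lie in $[1,\lambda_0]$.

By (V1), we may perturb the $t_l$ so that their images lie in $\mathcal O_{X,\eta}$. Here boundary variables are changed only by units.

For a polynomial $\Phi$ in variables $T_l$ of weights $w(t_l)$, let $\bar\Phi$ be obtained by setting the variables of weight $<\lambda_0$ to zero. All weights are at most $\lambda_0$. Hence an element of weight $\ge b\lambda_0$ has order $\ge b$, and its degree-$b$ part is the bar of its weight-$b\lambda_0$ part.

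There is a standard family $(g_i;b_i)$ at $\eta$ given by finite sums
$$g_i=\sum_{w(t^\alpha)\ge b_i\lambda_0}c_{i\alpha}t^\alpha, \tag{6.2}$$
in which the images of the $c_{i\alpha}$ lie in $\mathcal O_{X,\eta}$. In the ideal case, take generators of $I_\eta$ and use faithful flatness of completion.

In the scheme case, start with such expressions for the base family, with arbitrary coefficients. The images of the coefficients solve the linear equations $\sum c_{i\alpha}t^\alpha=0$, which are defined over $\mathcal O_{X,\eta}$. By flatness there are solutions in $\mathcal O_{X,\eta}$ with the same residues. Lifting them to $A$ gives elements of $I$ with the same degree-$b_i$ parts, hence a standard family.

Shrink $X$ so that the $t_l$ and $c_{i\alpha}$ are regular functions, the $t_l$ generate $I_V$, and the boundary variables are equations of the members of $E(\eta)$. Define
$$\Phi_i=\sum_{w(t^\alpha)=b_i\lambda_0}(c_{i\alpha}|_V)\,T^\alpha\ \in\ \mathcal O(V)[T].$$
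After shrinking again, the $g_i$ generate $I$ in the ideal case. In the scheme case, the sums (6.2) vanish on $X$ and $\operatorname{gr}_{I_V}\mathcal O_X=\mathcal O_V[T]/(\bar\Phi_i)$.

**Step 2: a jump forces an algebraic condition.** Let $x\in V$. Choose a coefficient field $K_x$ of $\widehat{\mathcal O}_{X,x}$, and lifts $s$ of regular parameters of $\mathcal O_{V,x}$. We get an embedding
$$K_x[[t,s]]\to\widehat{\mathcal O}_{X,x}.$$
By normal flatness it has the same excess as the embedding at $\eta$. By Proposition 5.1(a) and Lemma 4.1, it carries a frame of length $k$.

Lift the coefficients in (6.2) to $K_x[[t,s]]$. The resulting $g_i$ form a standard family at $x$, by (H1) in the scheme case.

Give each $t_l$ its previous weight, and give the variables $s$ an irrational weight $\varepsilon\in(0,1)$. This is a test at $x$, again denoted $w$, with $\lambda_k=\lambda$. In its graded ring $K_x[T,S]$, the homogeneous elements of rational weight are exactly those of $K_x[T]$. The weight-$b_i\lambda_0$ part of $g_i$ is $\Phi_i(x)$.

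Now suppose $\mu(x)>\lambda$. By Proposition 4.3(b), $w$ comes from a valuation on the ring $A_{k+1}$ of the frame at $x$. This valuation has weights $1$ and $\varepsilon$, and $w(R_{k+1})\ge\lambda$.

The inequality is strict. A monomial of weight exactly $b\lambda$ involves no variable of weight $\varepsilon$, so it has degree $b\lambda$. Since $\mu(x)>\lambda$, it cannot occur in a member of $R_{k+1}$ with mark $b$.

By Proposition 4.3(a), we can therefore raise $\lambda_k$. We obtain tests $w_\rho$ with $\lambda_k=\rho$, for all $\rho\ge\lambda$ close to $\lambda$, and $w_\lambda=w$. They are monomial in one system of coordinates $(t',s')$. Number it so that $w(s')=\varepsilon$, $w(t'_l)=w(t_l)$, and $t'_l=t_l$ for the boundary variables.

The functions $\rho\mapsto w_\rho(t'_l)$ and $\rho\mapsto\lambda_0(\rho)$ are affine and nondecreasing. Call their list the *pattern*. It is determined by the $M_j$ and $\nu_j$, and by the positions of the eliminated variables among $t'_1,\dots,t'_n$. Hence only finitely many patterns occur as $x$ varies.

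Given a pattern, call a monomial of $w$-weight $b\lambda_0$ *good* if its $w_\rho$-weight is at least $b\lambda_0(\rho)$ for $\rho>\lambda$. Consider the following condition on a point $v$ of $V$ with values in a field $L$.

> **(P)** There are weighted homogeneous coordinates $T'_l$ of $L[T]$, of weights $w(t_l)$, with $T'_l=T_l$ for the boundary variables. There are also weighted homogeneous $Q_{ij}\in L[T]$, of weights $(b_i-b_j)\lambda_0$, such that each $\Phi'_i=\sum_jQ_{ij}\Phi_j(v)$ involves only good monomials in $T'$. In the ideal case, $Q$ is the identity matrix. In the scheme case, the $\bar\Phi'_i$ generate the ideal $(\bar\Phi_j(v))$.

The point $x$ satisfies (P) for its own pattern. To see this, let $T'_l$ be the $w$-initial form of $t'_l$. The base family $F$ at $x$ satisfies $w_\rho(F)\ge\lambda_0(\rho)$. In the ideal case the same then holds for the $g_i$, and we are done.

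In the scheme case, the weight-$d_j\lambda_0$ part of each member $f_j$ of $F$ involves only good monomials. By Lemma 3.4, it is a homogeneous combination of the $\Phi_i(x)$. Select members of $F$ whose ordinary initial forms minimally generate $\operatorname{in}I$. Their degrees form a sublist of the $b_i$. Take their weighted initial parts as the $\Phi'_i$, filling the unused places with zeros.

**Step 3: the condition fails at $\eta$.** Suppose (6.1) is false. Since $V$ is irreducible, (P) holds for a single pattern at a dense set of points.

Condition (P) asserts that a finite system of polynomial equations over $\mathcal O(V)$ has a solution. The unknowns are the coefficients of the coordinate change, of its inverse, of $Q$, and, in the scheme case, of homogeneous expressions for the $\bar\Phi_j$ in terms of the $\bar\Phi'_i$. They are finite in number because all weights are positive.

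By Chevalley's theorem, (P) holds at $\eta$ over some extension $L$ of $K=k(\eta)$. Write $A=K[[t]]$ and pass to $L[[t]]$. By Lemma 4.5, the order of $R_{k+1}$ is still $\lambda$. Put
$$t'_l=T'_l(t),\qquad g'_i=\sum_jQ_{ij}(t)\,g_j .$$
Then $t'$ is a coordinate system and $(g'_i;b_i)$ is a standard family. Let $w_\rho$ be the valuation that is monomial in $t'$, with the weights given by the pattern. For $\rho>\lambda$ close to $\lambda$, it satisfies the numerical conditions (T1) and (T2).

Expand $g'_i$ in $t'$. Its terms of $w$-weight $b_i\lambda_0$ are good. All its other terms have $w$-weight at least $b_i\lambda_0+\delta$, for a fixed $\delta>0$. Since $w_\rho\ge w$, it follows that $w_\rho(g'_i)\ge b_i\lambda_0(\rho)$ for $\rho$ close to $\lambda$.

So $w_\rho$ is a test with $\lambda_k=\rho>\lambda$, with tail $(1,\dots,1)$, and with weight $1$ on the variables of $E^{>k}$. This contradicts (4.1), and proves (6.1). ∎

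## 7. Proofs of the main theorems

**The algorithm.** Let $C_i$ be the maximum locus of $\operatorname{inv}^+$ on $X_i$, with its reduced structure. It is closed by Theorem 6.1. Blow it up and repeat. Stop when $h=0$ everywhere in the ideal case, and when $X_i=\emptyset$ in the scheme case.

Since the formal fibres are regular, the pullback of $C_i$ to $\widehat{\mathcal O}_{X_i,x}$ is reduced. For $x\in C_i$ it is therefore the coordinate subspace of Corollary 5.3. So $C_i$ is regular and has snc with $E_i$, and the tower remains admissible. In the scheme case, $X_i$ is normally flat along $C_i$, by Lemma 3.1 and (H1).

**The maximum drops.** Away from $C_i$, the value of $\operatorname{inv}^+$ does not change. Let $x$ lie over $\bar x\in C_i$, with $\operatorname{inv}(x)=\operatorname{inv}(\bar x)$. By Proposition 5.1(c), $x$ lies on the strict transform of $N$, for a frame of maximal length. So $N$ is not the centre, and the last entry of the invariant is $0$.

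Let $J$ realize $\Gamma(\bar x)$. The exceptional divisor has exponent $\sum_J\mu_H-1$. By minimality of $\#J$, this is less than every $\mu_H$ with $H\in J$. Also, $x$ misses the transform of some $H_0\in J$.

Let $J'$ be a set occurring in the definition of $\Gamma(x)$. If $J'$ contains the exceptional divisor, replacing that divisor by $H_0$ gives a strictly larger triple at $\bar x$. If it does not, then $J'$ already occurs at $\bar x$ and differs from $J$. In both cases its triple is less than $\Gamma(\bar x)$. So the maximum value $\alpha_i$ of $\operatorname{inv}^+$ on $X_i$ strictly decreases with $i$.

**Termination.** We first show that $\operatorname{inv}^+$ stabilizes along every compatible sequence of points $x_i\in X_i$.

In the scheme case, the Hilbert series stabilizes by (H2) and (H3). Then $h$ has finitely many possible values, so it stabilizes. In both cases the embedding dimensions are bounded, and hence so are the lengths of the invariants.

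Once $\iota_k$ is constant, $s_k$ stabilizes. After that, Proposition 5.1(c) lets us transform a single frame of length $k$ indefinitely, keeping the marks of $R_{k+1}$ fixed. So $\nu_{k+1}$ and the $\mu_H$ have bounded denominators, and $\nu_{k+1}$ stabilizes. Finally the entries of $\Gamma$ stabilize in turn: $\#J$ is bounded, the sum has bounded denominator, and tuples of fixed length are well ordered.

Now suppose the algorithm does not stop. The sets
$$Y_i=\{x\in X_i:\operatorname{inv}^+(x)\ge\alpha_j\text{ for some }j\}$$
are nonempty, are closed by Theorem 6.1, and form an inverse system. They are compact Hausdorff in the constructible topology, so there is a compatible sequence $x_i\in Y_i$. For each $i$ there is $j\ge i$ with
$$\operatorname{inv}^+(x_i)\ge\alpha_j>\alpha_{j+1}\ge\operatorname{inv}^+(x_{j+1}).$$
This contradicts stabilization.

**Functoriality.** Pull the tower back by a regular morphism. By Lemma 4.5, and induction on the stage and the level, the pulled-back tower is admissible and its invariant is the pullback of $\operatorname{inv}^+$. Each pulled-back centre is reduced, and is either empty or the maximum locus. Omitting empty blow-ups affects no comparison of values. This proves functoriality, and completes the proof of **Theorem 1**.

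**Proof of Theorem 2.** Suppose a component of $C_i$ contains a generic point of $X_i$. By Lemma 3.1, it is the reduction of a connected component of $X_i$. That connected component satisfies (2), and blowing up deletes it.

Modify the tower by keeping each such component unchanged from then on, and removing it from the centre. This operation is functorial. The original tower ends with the empty scheme, so the modified tower satisfies (1) and (2).

For (3), let $x\in U$ and let $\mathfrak q$ be the minimal prime of $O$. It is permissible, so $\operatorname{ord}_{\mathfrak q}F\ge1$. Its height in $A$ is at most $r$ by (N3), and $\tau(F)\ge r$. There is no boundary at $x$.

As long as $\mathfrak q$ is nonzero in the current ring, fewer than $r$ variables have been eliminated. So $\tau\ge1$, and the current family has order $1$ both at $x$ and at $\mathfrak q$. Once $\mathfrak q$ becomes zero, the family vanishes. Thus $\operatorname{inv}(x)$ equals its value at the generic point. The first centre to contain $x$ therefore contains a whole component, which we have kept unchanged. This proves (3).

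For (4), recall that $h>1$ exactly at singular points. So $C_i\subset\operatorname{Sing}X_i$ until $X_i$ is regular. At a regular point with $s_0=0$, the invariant is $(1,0;\infty)$ and its level set contains the generic point. Hence all later nowhere dense centres have $s_0>0$, and lie in the boundary. ∎

We finish with the two questions of [BMT], for the algorithm with the conventions of §1.

**Corollary 7.1.** *Theorems 1 and 2 hold for noetherian formal $\mathbb Q$-schemes whose underlying reduced scheme is qe. In particular they hold for all formal varieties.*

*Proof.* Regularity, snc and normal flatness are understood on $\operatorname{Spec}A$, for affine opens $\operatorname{Spf}A$. Each such $A$ is qe by [NN, Theorem B]: a noetherian $\mathbb Q$-algebra that is complete along an ideal with qe quotient is qe.

An inclusion of affine opens induces isomorphisms of completed local rings at the closed points of the smaller one. Since $A$ is qe, the corresponding ring map is regular.

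Apply the theorem to the disjoint union of a finite affine cover. By functoriality, the two pullbacks of this sequence to a finite affine cover of the overlaps agree. So the centres glue, one blow-up at a time. ∎

**Corollary 7.2.** *Let $X$ be any noetherian scheme, and let $X\to Y_1$ and $X\to Y_2$ be regular morphisms to qe $\mathbb Q$-schemes. Then the resolutions of $Y_1$ and $Y_2$ given by Theorem 2, with empty boundary, pull back to the same sequence on $X$, up to empty blow-ups.*

*Proof.* Compare the unmodified towers. Suppose their pullbacks agree through the first $i$ nonempty blow-ups. At each point of that stage, frames from both towers induce frames for the same completed local ring, by Lemma 4.5. By Corollary 4.4 and induction on the level, the two pullbacks of $\operatorname{inv}^+$ agree, after omitting empty boundary members. Neither result requires $X$ to be qe.

The next nonempty centre in each pullback is the reduced maximum locus of this common function. So the pulled-back towers agree. The modification in the proof of Theorem 2 commutes with regular pullback, so the resolutions agree too. ∎
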